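\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}\newcommand{\EE}{\mathbb E}
\newcommand{\mm}{\mathfrak m}\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Per}{Per}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{The spectral gap of random translation surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotics of the first Laplace eigenvalue and of the Cheeger constant of a Masur--Veech random translation surface of unit area. As the genus $g$ tends to infinity, they are asymptotic in probability to $4\pi j_0^2\,g/\log g$ and $4\sqrt{\pi g/\log g}$, where $j_0$ is the first zero of the Bessel function $J_0$. Both quantities are governed by the largest flat disks in the surface.
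\end{abstract}

\maketitle

\section{Introduction}

We study how well connected a random translation surface of large genus is. For random hyperbolic surfaces this is a central problem: Mirzakhani \cite{Mir} showed that the Cheeger constant stays bounded below, and Anantharaman--Monk \cite{AM} showed that the first eigenvalue tends to $1/4$. Here we solve the corresponding problem for the flat metric of a random abelian differential.

Let $\mathcal H_g$ be the principal stratum of unit-area translation surfaces of genus $g$, with the Masur--Veech probability measure $\PP_g$ \cite{Mas,Vee}. For $X\in\mathcal H_g$, let $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of the flat Laplacian, defined by the form $\int|\nabla f|^2$ on $H^1(X)$. Let $j_0=2.4048\ldots$ be the first zero of $J_0$.

\begin{theorem}\label{thm:gap}
For every $\ep>0$,
\[
\lim_{g\to\infty}\PP_g\left(\left|\frac{\log g}{g}\,\lambda_1-4\pi j_0^2\right|<\ep\right)=1 .
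\]
The same holds for $\lambda_k$ whenever $1\le k\le g^{o(1)}$.
\end{theorem}

Write $|\Omega|$ for the area and $\Per(\Omega)$ for the perimeter of $\Omega\subseteq X$. The Cheeger constant $h(X)$ is the infimum of $\Per(\Omega)/|\Omega|$ over all $\Omega$ with $0<|\Omega|\le|X|/2$.

\begin{theorem}\label{thm:cheeger}
For every $\ep>0$,
\[
\lim_{g\to\infty}\PP_g\left(\left|\sqrt{\frac{\log g}{g}}\;h-4\sqrt\pi\right|<\ep\right)=1 .
\]
\end{theorem}

These values are the first Dirichlet eigenvalue and the ratio of perimeter to area of a Euclidean disk of area $(\log g)/4g$. We show that disks of almost this area occur, and that no other part of the surface is a worse bottleneck. In particular, if the area is scaled to be $g$, as for hyperbolic surfaces, then random translation surfaces have no uniform spectral gap, and they miss it by exactly a factor $\log g$.

\subsection*{History and tools}
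Masur--Rafi--Randecker bounded the expected covering radius in large genus \cite{MRR1} and found the distribution of short saddle connections \cite{MRR2}. Bowen--Rafi--Vallejos \cite{BRV} identified the Benjamini--Schramm limit. It contains arbitrarily large flat disks, which gives $\lambda_1=o(g)$, but a local limit gives no lower bound for $\lambda_1$. Rafi--Zorich \cite{RZ} showed that the Cheeger constant tends to zero for random flat spheres in the minimal stratum. We are not aware of an earlier lower bound for $\lambda_1$ or $h$ on $\mathcal H_g$ in large genus. That the largest hole determines the bottom of the spectrum is a familiar principle for Poisson obstacles in Euclidean space \cite{Szn}.

We work with Veech's zippered rectangles \cite{Vee} and compare the Masur--Veech measure with a Markov chain on a random graph. The change of variables behind this, the time reversal, and the use of flows of bounded energy come from Sabot's work on Dirichlet environments \cite{Sab1,Sab2}. From random graph theory we borrow the description of a density by short cycles \cite{Jan}, the exploration by random walks of \cite{BS}, and switchings \cite{Wor}. The comparison rests on Aggarwal's volume asymptotics \cite{Agg}. We bound exceptional sets by measure-preserving surgeries whose multiplicities we count. This technique goes back to Eskin--Masur--Zorich \cite{EMZ} and was used in large genus in \cite{MRR2}. Removing area to bound the size of flat disks is an idea from \cite{MRR1}.

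\subsection*{Further questions and remarks}
We treat only the principal stratum, which has full measure among all surfaces of genus $g$. Hyperelliptic components should behave differently.

\begin{question}
Is $\lambda_1$ asymptotic to $\pi j_0^2N/\log N$ on every non-hyperelliptic component of complex dimension $N\to\infty$? What is the order of the fluctuations of $\lambda_1$ on $\mathcal H_g$?
\end{question}

\subsection*{Outline of the paper}
Section~\ref{sec:bands} cuts the surface into rectangles, and Section~\ref{sec:model} compares their law with an independent model. Section~\ref{sec:generic} collects the properties of a generic decomposition. In Section~\ref{sec:iso}, we show that a set of small perimeter lies mostly far from the zeros. Short loops are counted in Section~\ref{sec:loops}, and the regions far from the zeros are described in Section~\ref{sec:holes}. We prove the theorems in Section~\ref{sec:proof}.

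\section{Translation surfaces and their bands}\label{sec:bands}

Throughout, we put
\[
n=2g-2,\quad N=2n+1,\quad d=2n+3,\quad u=\log g,\quad R=\sqrt{u/\pi},\quad K=u^{0.01}.
\]
Positive constants $c,C$ do not depend on $g$, and ``whp'' means with probability tending to $1$. Curves are polygonal. A closed curve is \emph{essential} if it is not null-homotopic in $X$.

Let $\mu$ be Lebesgue measure in period coordinates on the principal stratum, with labelled zeros and arbitrary area. Its complex dimension is $N$. By \cite[Theorem 1.4]{Agg},
\begin{equation}\label{eq:vol}
2N\,\mu(|X|\le1)=4\cdot2^{-n}\,(1+O(1/g)).
\end{equation}
From now on, $X$ has law proportional to $|X|e^{-|X|}d\mu$. Then $|X|=(4+o(1))g$ whp, and the unit-area rescaling of $X$ is independent of $|X|$ and has law $\PP_g$. So we must prove that $\lambda_k(X)\sim j_0^2/R^2$ and $h(X)\sim2/R$ in probability.

\begin{lemma}\label{lem:cyl}
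Whp $X$ has no cylinder of height at least $u^{1/4}$. In that case, if $s\ge u^{1/4}$ and a point has distance at least $s$ from all zeros, then the disk of radius $s/2$ around it is embedded.
\end{lemma}

\begin{proof}
The Siegel--Veech constant for cylinders filling at least a fraction $\tau$ of the area is $(1-\tau)^{N-2}(N-1)c_{\rm area}$ \cite{Vor}, and $c_{\rm area}\to1/2$ \cite{CMZ}. Hence, given $|X|\in[N/2,2N]$, the expected number of cylinders of height at least $b$ and circumference in $[w,2w]$ is at most $Cw^2e^{-cwb}$. The sum over dyadic $w$ is $O(b^{-2})$. If the smaller disk is not embedded, the immersed disk of radius $s$ overlaps its translate by a vector of length at most $s$. This gives a cylinder of height at least $\sqrt3s$.
\end{proof}

\subsection*{Bands}
Let $I$ be a vertical segment of length $t$ in $X$, going up from a regular point $x$ to a point $y$. The \emph{vertices} are the zeros, $x$ and $y$. Extend every horizontal ray from a vertex until it hits $I$. Almost surely this gives $2d-2$ segments, the \emph{prongs}. Together with $I$, they cut $X$ into $d$ rectangles, the \emph{bands}. Band $i$ has length $L_i$, height $H_i$ and area $a_i=L_iH_i$, and prong $e$ has length $z_e$. The top and the bottom of a band each contain one vertex. The \emph{star} of a vertex is the union of its prongs.

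We use two graphs. The directed graph $G$ has the bands as nodes, and each prong is an edge from the band below it to the band above it. The \emph{spine} has the vertices as nodes, and each band is an edge from its bottom vertex to its top vertex. Connected sets of bands and cycles always refer to the spine. Collapsing the stars and the horizontal segments of the bands is a homotopy equivalence from $X$ cut along $I$ to the spine. A curve \emph{traverses} a band if it runs through it between top and bottom.

The left sides of the bands are stacked along $I$. Let $\alpha(i)$ be the successor of $i$ in this stack, where the successor of the highest band is the lowest. Define $\beta$ in the same way from the right sides. Give the label $1$ to the band with the highest left side, $2$ to the band with the highest right side, and $3$ to the band below $x$. Label the two bands below the $j$th zero $2j+2$ and $2j+3$, in either order. Then
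\[
\beta=\alpha\sigma,\qquad \sigma=(1\,2\,3)(4\,5)(6\,7)\cdots(d-1\ d),
\]
and the prongs are $i\to\alpha(i)$ for $i\ne1$ and $i\to\beta(i)$ for $i\neq2$. Let $\mathcal A$ be the set of $\alpha$ for which $\alpha$ and $\alpha\sigma$ are both $d$-cycles.

The vector $z$ is a positive circulation on $G$, and $L_i$ is the flow through $i$. Conversely, any $\alpha\in\mathcal A$, positive circulation $z$ and positive heights $H$ define a pair $(X,I)$. The coordinates $(z,H)$ are linear in the periods of $X$ marked at $x$ and $y$. They are integral exactly when these periods lie in $\mathbb Z+i\mathbb Z$. Therefore
\begin{equation}\label{eq:m}
e^{-|X|}\,d\mu\,dx\,dt=e^{-\sum L_iH_i}\,dz\,dH=\prod_iL_i^{-1}\,dz\,\prod_ie^{-a_i}da_i ,
\end{equation}
where $dz$ is normalized by the integer circulations. Let $\mm$ be this measure, scaled so that $\mm(t\le1)=1$. Under $\mm$, the surface $X$ has the law above, $x$ is uniform in $X$, and $t$ is distributed by Lebesgue measure.

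For a prong $e$ from $i$ to $j$, put $p_e=z_e/L_i$ and $\check p_e=z_e/L_j$. For $i\ge3$, let $p_i$ be the value of $p_e$ on $i\to\alpha(i)$. The $p_e$ define a stochastic matrix $P$ with stationary measure $L$. Let $\ell$ be the stationary measure with $\sum\ell_i=2d$. Put
\[
\Delta'=\prod_{\nu\neq1}(1-\nu),\qquad \Theta=\frac1d\sum_i\frac{a_i}{\ell_i},
\]
where $\nu$ runs over the eigenvalues of $P$. Since $t=\sum H_i$, we have $L_i=(d\Theta/t)\,\ell_i$.

The Teichm\"uller flow rescales $t$ and fixes $(\alpha,p,a)$. So the law $\PP$ of $(\alpha,p,a)$ given $t$ does not depend on $t$. Let $\QQ$ be the \emph{independent model}: $\alpha$ is uniform in $\mathcal A$, the $p_i$ are uniform in $[0,1]$, the $a_i$ are exponential with mean $1$, and all are independent.

\begin{lemma}\label{lem:density}
The density of $\PP$ with respect to $\QQ$ is proportional to
\[
D=\frac{2}{\Delta'\,\Theta\,\ell_1\ell_2},
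\]
with $D=0$ if $G$ is not strongly connected. Moreover, $\#\mathcal A\cdot\EE_\QQ D=(2+o(1))N!$.
\end{lemma}

\begin{proof}
For $i\ge3$, replace the lengths of the two prongs leaving $i$ by $(L_i,p_i)$. This has Jacobian $L_i$. Put $s=\sum L_i$. The linear map that sends $L$ to $s$ and $d-1$ coordinates of $L(\Id-P)$ has determinant $\pm\Delta'$. Hence
\begin{equation}\label{eq:jac}
\prod_iL_i^{-1}\,dz=\frac{dp\,ds}{\Delta'L_1L_2}.
\end{equation}
We have $L=s\ell/2d$, and $t\le1$ means $s\ge2d^2\Theta$. Integrating \eqref{eq:jac} over these $s$ gives $D\,dp$. By \eqref{eq:vol}, the total mass of $\{t\le1\}$ in \eqref{eq:m}, with the $2^n$ labellings, is $2^n\int|X|e^{-|X|}d\mu=(2+o(1))N!$.
\end{proof}

\section{The independent model}\label{sec:model}

We show that events which hold whp for $\QQ$ also hold whp for $\PP$. Until Proposition~\ref{prop:contig}, all probabilities refer to $\QQ$.

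\begin{lemma}\label{lem:local}
We have $\#\mathcal A=(2+o(1))N!$. Let $\phi$ be a partial injection with $m\le u^C$ pairs. If $\phi$ or $\phi\sigma$ has a cycle, then $\alpha$ does not extend $\phi$. Otherwise it does so with probability $(1+O((m+1)^2/d))\,d^{-m}$.
\end{lemma}

\begin{proof}
Let $\tau$ be an even permutation of $b$ points with cycle lengths $c_j$. By \cite{Boc}, the number of $b$-cycles $\alpha$ for which $\alpha\tau$ is a $b$-cycle is
\[
(b-1)!\int_0^1\prod_j\big(v^{c_j}-(v-1)^{c_j}\big)\,dv .
\]
A transposition contributes the factor $2v-1$. If all but $O(m+1)$ points lie in transpositions, the integral is therefore $(2/b)(1+O((m+1)/b))$. Apply this first to $\sigma$. Then contract the pairs of $\phi$ in both $\alpha$ and $\alpha\sigma$. This turns the count of extensions of $\phi$ into the same count on $d-m$ points, for an even permutation that agrees with $\sigma$ outside $O(m)$ points.
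\end{proof}

\begin{lemma}\label{lem:graph}
There are $h_0,c_0>0$ such that whp the following hold.
\begin{itemize}
\item[(G1)] Every set $S$ of at most $3d/4$ bands is left by at least $h_0\#S$ prongs and entered by at least $h_0\#S$ prongs.
\item[(G2)] No connected set of at most $c_0u$ bands contains two distinct cycles. For each $m\le u$, there are at most $u^2C^m$ cycles with $m$ bands.
\end{itemize}
For fixed $m$, the number of bands within distance $m$ of $x$, $y$ or a cycle of length at most $m$ is bounded in probability.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:local}, the expected number of copies in the spine of a graph with $v$ nodes and $m\le u$ edges is at most $C^md^{v-m}$. There is an extra factor $C/d$ if the copy must contain $x$ or $y$. This gives (G2) and the last claim.

If no prong leaves $S$, then the top vertices of $S$ and the bands above them form a subgraph with more edges than nodes, or one that contains $y$ and a cycle. Whp no such subgraph has bounded size. The same applies to entering prongs. So (G1) holds for sets of bounded size.

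For the other sets, put $e(S)=\#(\alpha S\setminus S)+\#(\beta S\setminus S)$. This is invariant under complement, and it exceeds the number of leaving prongs, and the number of entering prongs, by at most $2$. Suppose $\#S=m\le d/2$ and $e(S)\le\delta m$. Then $\#(\sigma S\setminus S)\le\delta m$, so $S$ consists of at most $m/2$ transpositions of $\sigma$ and at most $\delta m+3$ other points. For small $\delta$ and $m\ge m_0$, there are at most $d\binom dm^{0.6}$ such sets. A uniform permutation maps all but $\delta m$ points of $S$ into $S$ with probability at most $d\binom dm^{-0.9}$. Conditioning on $\mathcal A$ costs a factor $O(d^2)$. The sum over $m\ge m_0$ tends to $0$ if $m_0$ is a large constant.
\end{proof}

Put $k=\lceil u^3\rceil$, $k'=k\lceil u\rceil$ and $W^m_j=\sum_iP^m(i,j)$. Let $\Pi$ be the matrix with all entries $1/d$. For a directed cycle $\gamma$ avoiding $x$ and $y$, let $p(\gamma)$ be the product of the transition probabilities along it. Let $Z_m$ be the sum of $p(\gamma)$ over these cycles of length $m$.

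\begin{lemma}\label{lem:walks}
\begin{enumerate}
\item[(a)] $\EE[W_j^mW_j^{m'}]=\frac32-\frac12(\frac23)^m+o(1)$, uniformly in $j$ and $m\le m'\le k'$.
\item[(b)] $\EE\|(\Id-\Pi)P^k\|_{\rm HS}^2\to0$.
\item[(c)] Whp $\max_jW_j^{k'}\le u^C$.
\item[(d)] $\EE\big(\sum_{r<m\le2k}(Z_m-1/m)\big)^2\le C(\frac23)^r+o(1)$ for fixed $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Run walks with transition matrix $P$ from uniform starting bands, and reveal a value of $\alpha$ only when a walk needs it. An arrival at a starting band or at a newly revealed band is a \emph{collision} if the top vertex of this band is $x$, $y$, or has been seen before. By Lemma~\ref{lem:local}, for at most $2u$ walks of length at most $u^5$, the probability of $i$ collisions is at most $(u^C/d)^i$. Two walks in the same new band choose the same prong with probability $2/3$. Two walks in the two new bands below a zero move to the same band with probability $1/2$.

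(a) The expectation is $d^2$ times the probability that two walks end at $j$. Regard the top vertex of $j$ as seen. Two collisions are needed, and three have probability $o(d^{-2})$. With exactly two, either the walks merge $b<m$ steps before the end, or the first walk starts on the second. These cases contribute $\sum_{b<m}\frac12(\frac23)^b+(\frac23)^m+o(1)$.

(b) The squared norm equals $\sum_{i,j}P^k(i,j)^2-\frac1d\sum_j(W_j^k)^2$. By (a), it suffices to show that two walks with a common start have a common end with probability at most $(\frac32+o(1))/d$. We may assume that there is at most one collision. Then two different trajectories must run together, split once, and merge once at equal times. This has probability at most
\[
\frac{1+o(1)}d\sum_{a\ge0}\frac13\Big(\frac23\Big)^a\sum_{b\ge0}\frac12\Big(\frac23\Big)^b=\frac{3/2+o(1)}{d}.
\]
Equal trajectories that visit at least $\sqrt k$ bands have probability at most $(2/3)^{\sqrt k-2}=o(1/d)$. Equal trajectories that visit fewer bands must close a cycle, which has probability $O(1/d)$. They must then make the same choice $\sqrt k/2$ times at one band, which has conditional probability $O(k^{-1/2})$.

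(c) For $q$ walks to end in the same band, $q-1$ collisions are needed. So $\EE\sum_j(W_j^{k'})^q\le d\,u^{Cq}$. Take $q=\lceil u\rceil$.

(d) By Lemma~\ref{lem:local}, a cycle can follow any word in $\alpha,\beta$ except $\alpha^m$ and $\beta^m$. So $\EE Z_m=(1-2^{1-m})/m+O(u^C/d)$. In $\EE[Z_mZ_{m'}]$, disjoint cycles contribute $\EE Z_m\,\EE Z_{m'}+O(u^C/d)$, and equal cycles contribute at most $C(2/3)^m$. Distinct intersecting cycles need three collisions and contribute $O(u^C/d)$.
\end{proof}

The \emph{tree model} of depth $m$ is a binary tree directed towards its root. Its leaves carry independent values $\ell$ with the Gamma law of density $ve^{-v}$. Each other node receives independent uniform fractions of the values of its two predecessors. Then every node has the same Gamma law.

\begin{lemma}\label{lem:limit}
Whp $\max_j\ell_j\le u^C$. The values $\ell_1,\ell_2,\ell_3$ converge in law to independent Gamma variables. For fixed $m$, the values of $\ell$ and $p$ up to $m$ steps backward from two uniformly chosen bands converge in law to two independent tree models.
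\end{lemma}

\begin{proof}
Since $P\Pi=\Pi$, we have $\|(\Id-\Pi)P^{k'}\|\le\|(\Id-\Pi)P^k\|^{\lceil u\rceil}$. So by Lemma~\ref{lem:walks}(b), whp $|\ell_j-2W_j^{k'}|\le1/d$ for all $j$. Part (c) gives the first claim. By (a), $\EE(W_j^{k'}-W_j^r)^2=\frac12(\frac23)^r+o(1)$. For fixed $r$, the backward neighbourhoods of depth $r$ of the bands in question are whp disjoint trees. On such a tree, $2W^r_j$ is the value of the root when all leaves have value $2$. It differs from the value in the tree model by $O((2/3)^{r/2})$ in $L^2$. Now let $r\to\infty$.
\end{proof}

\begin{lemma}\label{lem:tails}
Whp every connected set $U$ of bands satisfies
\[
\sum_{i\in U}\Big(a_i+|\log a_i|+|\log\ell_i|+\sum_{e\text{ leaving }i}|\log p_e|\Big)\le C(\#U+u).
\]
Moreover, $\Theta\to1$ in probability.
\end{lemma}

\begin{proof}
Fix $\alpha$ satisfying (G1). For a function $f$ on the bands, let $\bar f$ be its mean and $\nabla_ef$ its increment along $e$. We claim that for every set $U$ there is a $\theta$ with $|\theta_e|\le C$ and $\sum\theta_e^2\le C\#U$ such that
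\begin{equation}\label{eq:flow}
\sum_{i\in U}(f_i-\bar f)=\sum_e\theta_e\nabla_ef\qquad\text{for all }f.
\end{equation}
Given $f$, let $v(\tau)$ be the smaller of the sizes of $\{f>\tau\}$ and its complement. The left side of \eqref{eq:flow} is at most $\int\min(\#U,v(\tau))\,d\tau$. By (G1), this is at most $h_0^{-1}\sum\psi_e|\nabla_ef|$, where $\psi_e$ is the supremum of $\min(1,\#U/v(\tau))$ over the levels $\tau$ crossed by $e$. At most $8r$ prongs cross a level with $v(\tau)\le r$, so $\sum\psi_e^2\le C\#U$. The claim follows from the separation theorem for convex sets.

Take $f=\log\ell$. Then $\nabla_ef=(\log p_e+1)-(\log\check p_e+1)$. The variables $\log p_e+1$ are centred and have exponential moments, with two exceptions where $p_e=1$. They are independent for different initial bands. The reversed chain has the same eigenvalues, so \eqref{eq:jac} and its reversed version give
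\[
dp=\frac{\ell_1\ell_2}{\ell_{\alpha(1)}\ell_{\beta(2)}}\,d\check p=\frac{\ell_1\ell_2}{p_3(1-p_3)\ell_3^2}\,d\check p .
\]
Let $\mathcal E$ be the event that this ratio is at most a constant $M$. By Lemma~\ref{lem:limit}, its probability is close to $1$ for large $M$. On $\mathcal E$, the law of $\check p$ is at most $M$ times the product measure. By Cauchy--Schwarz,
\begin{equation}\label{eq:exp}
\EE\Big[1_{\mathcal E}\exp\Big(c\,\Big|\sum_{i\in U}(f_i-\bar f)\Big|\Big)\,\Big|\,\alpha\Big]\le CM\,e^{C\#U}.
\end{equation}
There are at most $dC^m$ connected sets of size $m$. A union bound over these sets and their subsets gives the first claim, with $f_i-\bar f$ in place of $\log\ell_i$. In particular, the mean of $|f-\bar f|$ is bounded. By Lemma~\ref{lem:limit}, a positive proportion of the $\ell_i$ lie in $[1,2]$. So whp $|\bar f|\le C$, and the first claim follows.

Fix a large $m$. Suppose that the backward neighbourhood of depth $m$ of $j$ is a tree avoiding $x$ and $y$, and let $U$ be its set of leaves. The inequality of the means gives
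\[
\ell_j\ge\exp\Big(2^{-m}\sum_{i\in U}f_i\Big)\prod_ep_e^{\,2^{-{\rm depth}(e)}} .
\]
The product has a finite moment of order $-7/4$. By \eqref{eq:exp} and H\"older's inequality, $\ell_j^{-3/2}$ has bounded expectation on $\mathcal E\cap\{|\bar f|\le C\}$. So the sum of $\ell_j^{-3/2}$ over these $j$ is $O(d)$ in probability. The number of other $j$ is bounded in probability, by Lemma~\ref{lem:graph}. Each of them is reached from a band of the first kind by a directed path of bounded length, chosen in terms of $\alpha$. So they too have $\ell_j^{-3/2}=O(d)$ in probability. Thus the $1/\ell_j$ are uniformly integrable. A Gamma variable has $\EE[1/\ell]=1$, and Lemma~\ref{lem:limit} gives $\Theta\to1$.
\end{proof}

\begin{proposition}\label{prop:contig}
If $\QQ(E_g)\to0$, then $\PP(E_g)\to0$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:density} and \ref{lem:local}, $\EE_\QQ D\to1$. We show that $\liminf_g\EE_\QQ\min(D,M)$ tends to $1$ as $M\to\infty$. Then $D$ is uniformly integrable, which proves the proposition.

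By Lemma~\ref{lem:walks}(b), $\sum_{\nu\ne1}|\nu|^{2k}\to0$ in probability. Hence
\[
-\log\Delta'=\sum_{m\le2k}\frac{\tr P^m-1}{m}+o(1).
\]
In the traces, keep only the powers of the cycles of length at most $r$, and the longer cycles run through once. With Lemma~\ref{lem:walks}(d), this gives
\[
\frac1{\Delta'}\ge e^{-o_r(1)}\,Y_r,\qquad Y_r=\exp\Big(-\sum_{m\le r}\frac1m\Big)\prod_{|\gamma|\le r}\frac1{1-p(\gamma)},
\]
where $o_r(1)$ tends to $0$ in probability as $g\to\infty$ and then $r\to\infty$.

By Lemma~\ref{lem:local} and the method of factorial moments \cite{Bol}, the numbers of directed cycles of lengths $m\le r$ converge to independent Poisson variables of means $(2^m-2)/m$. Whp these cycles are disjoint from each other and from any fixed backward neighbourhoods of the bands $1$ and $2$. So $(Y_r,\ell_1,\ell_2)$ converges in law to an independent triple $(Y_r^\infty,\ell,\ell')$.

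For $|\gamma|=m$, we have $\EE[p(\gamma)/(1-p(\gamma))]=\sum_{j\ge2}j^{-m}$, and the second moment is $O(3^{-m})$ for $m\ge3$. Hence $Y_r^\infty$ converges in $L^1$ to some $Y$, and
\begin{align*}
\log\EE Y&=\lim_{J\to\infty}\sum_{m\ge1}\frac1m\Big((2^m-2)\sum_{j=2}^Jj^{-m}-1\Big)\\
&=\lim_{J\to\infty}\Big(\log\frac{J(J-1)}2-2\log J\Big)=-\log2 .
\end{align*}
Since $\Theta\to1$, we get $\liminf\EE_\QQ\min(D,M)\ge\EE\min(2Y/\ell\ell',M)$. This tends to $1$ as $M\to\infty$.
\end{proof}

\section{Generic decompositions}\label{sec:generic}

Let $1\le\Lambda\le u$. A \emph{random segment of scale $\Lambda$} has $x$ uniform in $X$ and $t$ uniform in $[d/\Lambda,2d/\Lambda]$. Its bands typically have length about $\Lambda$ and height about $1/\Lambda$. The vertical flow preserves area. So for fixed $X$ with $|X|\ge0.9d$, a curve $\gamma$ and a set $\Omega$,
\begin{equation}\label{eq:cross}
\EE\,\#(I\cap\gamma)\le3\,{\rm length}(\gamma)/\Lambda,\qquad\EE\,{\rm length}(I\cap\Omega)\le3|\Omega|/\Lambda .
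\end{equation}

\begin{definition}
Put $\xi_i=a_i+|\log a_i|+\sum_e|\log(z_e/\Lambda)|$, where $e$ runs over the prongs entering or leaving $i$. The pair $(X,I)$ is \emph{generic} if (G1) and (G2) hold and, for a large constant $C_0$,
\begin{itemize}
\item[(G3)] $\sum_{i\in U}\xi_i\le C_0(\#U+u)$ for every connected set $U$;
\item[(G4)] $\max L_i\le u^{C_0}\Lambda$, $\ \sum a_i^2\le3d$, and $|X|\ge0.9d$.
\end{itemize}
\end{definition}

By Section~\ref{sec:model}, $(X,I)$ is generic whp. Consequently, for any given $\Lambda=\Lambda(g)$, whp $X$ is such that a random segment of scale $\Lambda$ is generic with probability $1-o(1)$. This lets us choose $I$ after a curve or a set in $X$ has been given.

For a large constant $\kappa$, call a band \emph{good} if $\xi_i\le\kappa$, and \emph{bad} otherwise. For a good band, $a_i$, $L_i/\Lambda$, $\Lambda H_i$ and the adjacent $z_e/\Lambda$ are bounded above and below in terms of $\kappa$.

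\begin{lemma}\label{lem:core}
A generic pair has sets $\mathcal C^+,\mathcal C^-$ of good bands with the following properties. Every $S\subseteq\mathcal C^+$ with $\#S\le2d/3$ sends at least $h_0\#S/2$ prongs into $\mathcal C^+\setminus S$. The same holds for $\mathcal C^-$ with directions reversed. Every connected set $U$ has at most $C(\#U+u)/\kappa$ bands outside $\mathcal C^+\cap\mathcal C^-$, where $C$ is independent of $\kappa$.
\end{lemma}

\begin{proof}
Let $B$ be the set of bad bands. For a set $V$ of good bands, let $\Phi(V)$ be the number of prongs from $V$ to good bands outside $V$, minus $h_0\#V/2$. Choose $V$ minimizing $\Phi$ subject to $\#V\le3d/4$. Every component $V'$ of $V$ has $\Phi(V')\le0$. By (G1), it sends at least $h_0\#V'/2$ prongs into $B$. So $\#V\le C\#B\le Cd/\kappa\le d/12$. Let $\mathcal C^+$ be the complement of $B\cup V$. The inequality $\Phi(V\cup S)\ge\Phi(V)$ is the first claim.

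Given $U$, add to it the components of $V$ that it meets, of total size $w$, and their bad neighbours. The new set is connected, has at most $\#U+3w$ bands, and contains at least $h_0w/4$ bad ones. Now (G3) bounds both $w$ and the number of bad bands by $C(\#U+u)/\kappa$. The construction of $\mathcal C^-$ is symmetric.
\end{proof}

Next we count the bands that short curves can reach. Call a band \emph{thin} if $H_i<1/(K\Lambda)$. A \emph{cluster} is a component of the subgraph of the spine formed by all vertices and the thin bands. Let $\Gamma$ be the graph in which two bands are adjacent if they are incident to a common cluster, or if they have sides within distance $u^2$ along $I$.

A curve of vertical variation $v$ traverses bands that are not thin at most $K\Lambda v$ times. So if it crosses $I$ at most $b$ times, then
\begin{equation}\label{eq:steps}
\text{the bands it meets have $\Gamma$-diameter at most }C(K\Lambda v+b+1).
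\end{equation}
A thin band has $\xi_i\ge\log K-1$. So for a generic pair, at most half of any connected set of at least $u$ bands is thin. Thus clusters have fewer than $u$ bands. Consecutive bands along $I$ form connected sets, so $\Gamma$ has degree at most $u^C$.

\begin{lemma}\label{lem:growth}
Whp every ball of radius $u^{0.9}$ in $X$ has area at most $\exp(u^{0.92})$.
\end{lemma}

\begin{proof}
Given a ball, use \eqref{eq:cross} to choose a generic segment of scale $1$ such that, for half of the points of the ball, a shortest path to the centre crosses $I$ at most $Cu^{0.9}$ times. By \eqref{eq:steps}, these points lie in at most $\exp(Cu^{0.91}\log u)$ bands. Each band has area at most $Cu$ by (G3).
\end{proof}

\section{Isoperimetry near the zeros}\label{sec:iso}

We use two classical inequalities for flat surfaces with cone angles $4\pi$; see \cite[Chapter 1]{BZ}. The first is Weil's inequality: if the surface is simply connected, then $\Per(\Omega)^2\ge4\pi|\Omega|$. The second is Fiala's inequality. Let $U$ be a polygonal domain, let $U_\tau$ be the set of its points at distance more than $\tau$ from $\partial U$, and let $n(U_\tau)$ be the number of zeros in $U_\tau$. Then, for almost every $\tau$,
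\[
\Per(U_\tau)\le\Per(U)-2\pi\int_0^\tau\big(\chi(U_v)+n(U_v)\big)\,dv .
\]

Let $F_s$ be the set of points at distance at least $s$ from all zeros. If $U$ is a disk or an annulus, then $\chi(U_v)\ge0$. So the collar $U\setminus U_{2s}$ has area at most $2s\Per(U)$, and $n(U_s)\le\Per(U)/2\pi s$. Every point of $U_{2s}\setminus F_s$ is joined to a zero in $U_s$ by a straight segment shorter than $s$. These segments cover area at most $2\pi s^2$ for each zero. Hence
\begin{equation}\label{eq:fiala}
|U\setminus F_s|\le3s\Per(U).
\end{equation}

\begin{proposition}\label{prop:iso}
For every $\ep>0$ there is $\eta>0$ such that whp every $\Omega\subseteq X$ with $|\Omega|\le|X|/2$ satisfies
\[
|\Omega\setminus F_{\eta R}|\le\ep R\Per(\Omega)+\ep|\Omega| .
\]
\end{proposition}

\begin{proof}
By approximation, assume that $\Omega$ is open and polygonal. Put $s=\eta R$ and $\Lambda=\sqrt\eta R$. Choose a generic segment of scale $\Lambda$ with ${\rm length}(I\cap\Omega)\le C|\Omega|/\Lambda$. Fix $\kappa$ large, independently of $\eta$, and write $\mathcal C$ for $\mathcal C^+$ and for the union of its bands. We first show that
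\begin{equation}\label{eq:core}
|\Omega\cap\mathcal C|\le C\Lambda\Per(\Omega).
\end{equation}

Let $S$ be the set of bands in $\mathcal C$ of which $\Omega$ fills at least two thirds. They have area at most $3|X|/4$. By (G4) and Lemma~\ref{lem:core}, the bands outside $\mathcal C$ have area at most $|X|/8$. So $\#(\mathcal C\setminus S)\ge cd$, and at least $c\#S$ prongs join $S$ and $\mathcal C\setminus S$.

The map ${\rm diag}(1/\Lambda,\Lambda)$ multiplies lengths by at most $\Lambda$. It takes good bands, and pairs of good bands glued along a prong, into a compact family of domains. The relative isoperimetric inequality in these domains gives two bounds. For each of the prongs just found, $\Omega$ has perimeter at least $c/\Lambda$ in the two adjacent bands. In each band of $\mathcal C\setminus S$, the area of $\Omega$ is at most $C\Lambda$ times its perimeter there. Summing gives \eqref{eq:core}.

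The bands traversed by curves in a component $U$ of $\Omega\setminus I$ form a connected set. Call $U$ \emph{large} if this set has more than $c_0u$ bands, and \emph{small} otherwise.

Let $V$ be the set of bands traversed in large components. By (G3), applied to the components of $V$ together with their neighbours, the large components have total area at most $C\#V$. By Lemma~\ref{lem:core}, at least half of $V$ lies in $\mathcal C$. In a band $i\in V\cap\mathcal C$, every horizontal segment lies in $\Omega$ or meets $\partial\Omega$. So $\Omega$ has area at least $a_i/2$ or perimeter at least $H_i/2$ in this band. With \eqref{eq:core}, we get $\#V\le C\Lambda\Per(\Omega)$.

If $U$ is small, then by (G2) the image of $\pi_1(U)$ in the fundamental group of $X$ cut along $I$ is cyclic. Lift $U$ to the corresponding cover and fill in its contractible holes. The result is a disk or an annulus whose perimeter is no larger, so $U$ satisfies \eqref{eq:fiala}. Adding up,
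\[
|\Omega\setminus F_s|\le C\Lambda\Per(\Omega)+3s\big(\Per(\Omega)+C|\Omega|/\Lambda\big)\le C\sqrt\eta\,\big(R\Per(\Omega)+|\Omega|\big).\qedhere
\]
\end{proof}

\section{Short loops}\label{sec:loops}

To apply Weil's inequality, we will need to know that large flat regions carry no topology. We first show that few places in $X$ carry any. If there were many short loops, we could merge a bounded number of them into one curve in too many ways.

\begin{proposition}\label{prop:loops}
For every $\ep>0$, whp at most $g^\ep$ zeros lie on essential closed curves of length at most $u^{0.88}$.
\end{proposition}

\begin{proof}
Take $\Lambda=u$. Let $\mathcal B$ be the set of generic pairs of scale $\Lambda$ for which Lemma~\ref{lem:growth} holds and at least $g^\ep/2$ zeros lie on such curves disjoint from $I$. By \eqref{eq:cross}, a random segment meets a given such curve with probability $o(1)$. So it suffices to prove that $\mm(\mathcal B)=o(d/\Lambda)$.

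Call two vertices \emph{linked} if their stars are joined by a curve of length at most $4u^{0.88}$ that does not cross $I$. Each vertex is linked to at most $M=g^{o(1)}$ others. Indeed, by (G4), the $1$-neighbourhood of all these curves is covered by $u^C$ balls of radius $u^{0.9}$. The bands they traverse form a connected set. If there are more than $u$ of them, then by (G3) half of them have $L_i\ge1$ and are not thin. Each of these meets the neighbourhood in area at least $1/(K\Lambda)$. Now apply Lemma~\ref{lem:growth}.

\emph{Choosing bands.} Follow one of our curves until the traversed bands first contain a cycle $Z$. At that moment it returns to a star that it has visited before. For each $i\in Z$, both end vertices of $i$ are joined to this star by arcs of the curve that do not traverse $i$. We replace excursions into a band without a traversal by horizontal segments, which does not increase length.

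A given band lies on $Z$ for at most $2M$ of the zeros. By (G2), for small $c_1>0$ there are at most $g^{\ep/4}$ cycles with fewer than $c_1u$ bands. By Lemma~\ref{lem:core}, for large $\kappa$, each longer cycle contains a band of $\mathcal C^+\cap\mathcal C^-$ not incident to $x$ or $y$. This gives $g^{\ep-o(1)}$ distinct bands. Put $\delta=u^{-2}$, and fix an integer $J>4/\ep$ coprime to $6$, with $J\ge5$. By the pigeonhole principle and a greedy choice, we can keep $g^{\ep/2}$ of these bands such that
\begin{itemize}
\item their lengths $L_i$ differ by at most $\delta$;
\item the end vertices of two different ones are not linked, and are further apart in the spine than a large constant depending on $J$.
\end{itemize}
By the Erd\H os--Szekeres theorem, there are at least $cg^{\ep J/2}$ tuples $A=(i_1,\dots,i_J)$ of these bands that are increasing in the order of the left sides on $I$ and monotone in the order of the right sides. We read their indices modulo $J$.

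For all $r,s$, there is a directed path of length $O(u)$ from $i_r$ to $i_s$ whose interior consists of good bands outside $A$. To see this, grow a set forward from $i_r$ in $\mathcal C^+$ and a set backward from $i_s$ in $\mathcal C^-$. By Lemma~\ref{lem:core}, each grows by a constant factor per step. It has more than $8J/h_0$ bands before it can meet another band of $A$. After that, avoiding $A$ only lowers the growth factor. Both sets eventually exceed $d/2+J$, so they meet outside $A$.

Let $\pi_{rs}$ be the lexicographically first shortest path from $i_r$ to $i_s$ with interior outside $A$, among those that use only prongs with $z_e\ge1$ and bands with $1/(K\Lambda)\le H_i\le K/\Lambda$. It has length $O(u)$.

\emph{The surgery.} Keep all heights. Put $w_s=L_{i_s}+\delta-L_{i_{s+2}}\in[0,2\delta]$. For all $r,s$, add $w_s/J$ to $z$ along $\pi_{r,s+2}$. Then let the prongs that entered $i_{s+2}$ enter $i_s$ instead. The result is a positive circulation with flow $L_{i_s}+\delta$ through $i_s$. The first return maps to $A$ of the new $\alpha$ and $\beta$ shift the indices by $-1$ or $-3$. So both are again $d$-cycles, and we obtain a pair $(X',I')$ with the same $t$.

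For fixed $A$, the surgery is injective. Indeed, it does not change the set $\{e:z_e\ge1\}$, so the paths, then the $w_s$, and then $z$ can be recovered. It also preserves $dz$. The old and the new spaces of circulations share the subspace of circulations with zero flow through $A$. In both cases, the flows through $A$ identify the quotient with $\mathbb R^J$, and the paths $\pi_{rs}$ show that this identification respects the integer lattices. The surgery is piecewise affine, with linear part the identity on the subspace and on the quotient.

The area changes by $O(\delta uK/\Lambda)=o(1)$. So the surgery preserves $\mm$ up to a factor $1+o(1)$. Since $\delta K\Lambda\to0$, the two surfaces, cut along the segment and with the bands of $A$ removed, are $(1+o(1))$-bi-Lipschitz.

\emph{The multiplicity.} Fix an image $(X',I')$ and one preimage, with surface $X_1$ and tuple $A_1$. Consider a curve in $X'$ of length at most $2u^{0.88}$ that starts on a given star and does not cross $I'$. After its last contact with the bands of $A_1$, it corresponds to a curve of length at most $4u^{0.88}$ in $X_1$. So such curves reach at most $(2J+1)M$ stars.

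For any preimage with tuple $A$, two such curves lead from the star of the bottom vertex of $i_s$ in $X'$ to the star of the top vertex of $i_{s+2}$. As $J$ is odd, there are at most $d\,(CM)^{2J}$ possible tuples. Therefore
\[
cg^{\ep J/2}\,\mm(\mathcal B)\le d\,(CM)^{2J}\cdot2d/\Lambda ,
\]
and $\ep J/2>2$ finishes the proof.
\end{proof}

\section{Large flat regions}\label{sec:holes}

A \emph{flat square} is an embedded open square with horizontal and vertical sides that contains no zero. At a scale $\Lambda$ well below $R$, flat squares are covered by few bands of large area. This lets us use the independence of the $a_i$ in \eqref{eq:m}.

\begin{proposition}\label{prop:squares}
Fix $\ep,\eta>0$ and $q\in\mathbb N$. Whp the following hold for flat squares of side $s=\eta R$.
\begin{enumerate}
\item[(a)] If a curve of length at most $u^{0.51}$ visits the centres of at most $q$ such squares, then their union has area at most $(1+\ep)u$.
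\item[(b)] No essential closed curve of length at most $u^{0.51}$ passes through both a zero and the centre of such a square.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\Lambda=u^{0.4}$. Suppose that a curve $\gamma$ and some squares violate (a) or (b). By \eqref{eq:cross}, with probability $1-o(1)$ a random segment is generic, has no endpoint in the squares, crosses $\gamma$ at most $u^{0.12}$ times, and crosses each square in at most $u^{0.105}$ chords. Let $\mathcal B$ be the set of pairs that arise in this way. In case (b), we include only surfaces that satisfy Proposition~\ref{prop:loops} with exponent $\eta^2/10$. It suffices to show that $\mm(\mathcal B)=o(d/\Lambda)$.

\emph{Covering the squares.} A part of a square between two consecutive chords lies in a single band, whose length is the width of the part. We select this band if its length is at least $\Lambda/K$. Each square has at most two other parts. If such a part has width at least $K\Lambda$, we select all bands that meet it. They form a connected set and have $L_i\ge K\Lambda$. So by (G3) there are $O(u/\log u)$ of them. The parts that we ignore have total area $o(u)$.

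The selected bands form at most $u^{0.11}$ connected pieces, of total size $O(u/\log u)$. Let $U$ be the set of selected bands with $a_i>1$. Then $\sum_Ua_i\ge A_0$, where $A_0=(1+\ep/2)u$ in case (a) and $A_0=s^2/2$ in case (b). By (G3), we also have
\[
\sum_{i\in U}H_i\le\frac K\Lambda\sum_{i\in U}a_i\le Cu^{0.72}.
\]
Choose a band that meets $\gamma$ as the \emph{root}. In case (b), choose it incident to the zero on $\gamma$. By \eqref{eq:steps}, the bands containing the centres are within $\Gamma$-distance $u^{0.93}$ of the root. Each piece meets the horizontal line through the centre of its square. So it is within $\Gamma$-distance $u^{0.11}$ of one of these bands.

\emph{Removing area.} Let $\mathcal B_U$ be the part of $\mathcal B$ with a given set $U$. Let $\mathcal B_U'$ consist of all pairs obtained from $\mathcal B_U$ by replacing the $a_i$, $i\in U$, with arbitrary values in $(0,1]$, while keeping $\alpha$, $z$ and the other areas. A sum of $o(u)$ independent exponential variables exceeds $A_0$ with probability at most $e^{-A_0+o(u)}$, and they are all at most $1$ with probability $e^{-o(u)}$. So \eqref{eq:m} gives
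\[
\mm(\mathcal B_U)\le e^{-A_0+o(u)}\,\mm(\mathcal B'_U).
\]
The replacement lowers heights, so $t\le2d/\Lambda$ on $\mathcal B_U'$. It remains to bound the number of sets $U$ for which a given pair $Y$ lies in $\mathcal B_U'$.

Under the replacement, clusters only grow, and they still have at most $u^C$ bands. The sides of the bands move along $I$ by $O(u^{0.72})$. Hence the graph $\Gamma$ of $Y$ has degree at most $u^C$. It contains the paths found above, because their steps join bands that were incident to a common cluster or touched across $I$. There are at most $C^m$ connected sets of size $m$ through a given band. So, given the root, the number of possible $U$ is at most
\[
\exp\big(Cu^{0.93}\log u+Cu^{0.22}\log u+Cu/\log u\big)=e^{o(u)} .
\]
In case (a), there are $d=e^{u+O(1)}$ possible roots. Thus $\mm(\mathcal B)\le e^{-\ep u/2+o(u)}d/\Lambda$.

In case (b), fix one preimage of $Y$, with surface $X_1$ and set $U_1$. Consider any other preimage $X_2$ with its curve $\gamma$. If $\gamma$ meets a band of $U_1$, then the root is within $\Gamma$-distance $u^{0.93}$ of $U_1$ in $Y$. This leaves $e^{o(u)}$ roots.

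Otherwise, every band met by $\gamma$ is no higher in $X_1$ than in $X_2$. Deform the heights linearly from $X_2$ to $X_1$ and carry $\gamma$ along, reconnecting it along $I$ at each crossing. We obtain an essential closed curve in $X_1$ through the same zero, of length at most $u^{0.51}+Cu^{0.12+0.72}\le u^{0.88}$. This leaves at most $4g^{\eta^2/10}$ roots. Since $A_0=\eta^2u/2\pi$ and $2\pi<10$, we again get $\mm(\mathcal B)=o(d/\Lambda)$.
\end{proof}

\begin{proposition}\label{prop:clusters}
Fix $\ep,\eta>0$ and put $F=F_{\eta R}$. Whp every component $\mathcal K$ of the open $R/\ep$-neighbourhood of $F$ has $|F\cap\mathcal K|\le(1+\ep)\pi R^2$ and contains no essential closed curve.
\end{proposition}

\begin{proof}
Put $s=\eta R$, and choose a maximal $s/4$-separated subset of $F\cap\mathcal K$. By Lemma~\ref{lem:cyl}, its points are the centres of flat squares of side $s/2$. These squares cover $F\cap\mathcal K$ and contain disjoint disks of radius $s/8$. Joining centres at distance at most $2R/\ep+s$ gives a connected graph.

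Let $q$ be a constant such that $q$ of the disks have total area at least $3u$. If there were $q$ centres, a connected subgraph on $q$ of them would violate Proposition~\ref{prop:squares}(a) with $\ep=1$. So there are fewer than $q$ centres, and the same proposition gives the area bound.

Thus $\mathcal K$ is covered by a bounded number of balls of radius $O(R)$ around the centres. Every closed curve in $\mathcal K$ is therefore freely homotopic in $X$ to a product of loops of length $O(R)$ based at one centre. Moreover, every point of $X$ is within $4R$ of a zero. Otherwise Lemma~\ref{lem:cyl} would give a flat square of side $2R$ and area $4u/\pi$, contradicting Proposition~\ref{prop:squares}(a). So each of these loops can be extended by a detour to a zero. By Proposition~\ref{prop:squares}(b), all of them are null-homotopic.
\end{proof}

The constant in the area bound is attained.

\begin{proposition}\label{prop:disks}
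For every $\ep\in(0,1)$, whp $X$ contains $g^{\ep/2}$ disjoint embedded Euclidean disks of radius $\rho=R\sqrt{(1-\ep)/(1+\ep)}$.
\end{proposition}

\begin{proof}
Choose a finite vertical stack of rectangles in the plane, of total area less than $(1+\ep)\pi$, that contains the closed unit disk in its interior. By inserting very low rectangles, we may assume that consecutive rectangles have their left sides or their right sides aligned. Let their heights be $y_1,\dots,y_m$.

A directed path $i_1\to\dots\to i_m$ in $G$ is such a stack. A step by $\alpha$ aligns the left sides, and a step by $\beta$ aligns the right sides. Up to scale, the lengths of its bands and prongs are determined by $\ell_{i_1}$, the $p_{i_j}$, and the flows that enter the path from the side. In the tree model these are independent and have positive densities. So with positive probability the normalized lengths are close to those of our stack, and the prongs of the path cover the corresponding chords of the disk with a fixed margin. By Lemma~\ref{lem:limit} and Chebyshev's inequality, whp under $\QQ$ there are at least $cd$ disjoint paths of this kind, with $\sum_jy_j\ell_{i_j}<(1+\ep)\pi$.

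The areas are independent of $(\alpha,p)$. Each such path satisfies $0\le a_{i_j}-\rho^2y_j\ell_{i_j}\le1$ for all $j$ with probability at least $c\,e^{-(1+\ep)\pi\rho^2}=c\,g^{\ep-1}$, independently of the other paths. So whp at least $g^{\ep/2}$ paths do. By Proposition~\ref{prop:contig}, this and $\Theta\to1$ also hold under $\PP$. Now take $t=d/\rho$. Then $L_{i_j}=(1+o(1))\rho\,\ell_{i_j}$ and $H_{i_j}=(1+o(1))\rho\,y_j$. So the bands of each of these paths contain a disk of radius $\rho$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

The disks of Proposition~\ref{prop:disks} give $h(X)\le2/\rho$. Their first Dirichlet eigenfunctions give $\lambda_k(X)\le j_0^2/\rho^2$ for all $k\le g^{\ep/2}-1$. As $\ep$ is arbitrary, the upper bounds follow.

For the lower bounds, fix a small $\ep>0$. Take $\eta$ from Proposition~\ref{prop:iso}, put $F=F_{\eta R}$ and $r=R/\ep$, and assume the conclusions of Propositions~\ref{prop:iso} and \ref{prop:clusters}. Put $R'=R\sqrt{1+5\sqrt\ep}$. For sets $\Omega$ with $|\Omega|\le|X|/2$, and components $\mathcal K$ as in Proposition~\ref{prop:clusters}, we have
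\begin{align}
\Per(\Omega)&\ge|\Omega|/(2\ep R)&&\text{if }\Omega\cap F=\emptyset,\label{eq:i1}\\
\Per(\Omega)^2&\ge4\pi|\Omega|&&\text{if }\Omega\subseteq\mathcal K,\label{eq:i2}\\
\Per(\Omega)&\ge2|\Omega|/(\sqrt\ep R)&&\text{if }\Omega\subseteq\mathcal K\text{ and }|\Omega|\ge\pi R'^2.\label{eq:i3}
\end{align}
Indeed, \eqref{eq:i1} is Proposition~\ref{prop:iso}. The set $\mathcal K$ lifts to the universal cover, so \eqref{eq:i2} is Weil's inequality. For $\Omega\subseteq\mathcal K$, the two propositions give $(1-\ep)|\Omega|\le(1+\ep)\pi R^2+\ep R\Per(\Omega)$, which implies \eqref{eq:i3}.

\begin{proof}[Proof of Theorem~\ref{thm:cheeger}]
Let $|\Omega|\le|X|/2$. By the coarea formula, for some $\tau\in(0,r)$ the points of $\Omega$ at distance $\tau$ from $F$ form a set of length at most $|\Omega|/r$. Cut $\Omega$ along this set. Each piece is disjoint from $F$ or lies in some $\mathcal K$. By \eqref{eq:i1}--\eqref{eq:i3}, its perimeter is at least $2/R'$ times its area. Hence $h(X)\ge2/R'-2\ep/R$. Let $\ep\to0$ and rescale to unit area.
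\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Write $\|\cdot\|$ for the $L^2$ norm. Let $f$ be the positive or the negative part of a first eigenfunction, chosen so that $|\{f>0\}|\le|X|/2$. Then $\|\nabla f\|^2=\lambda_1\|f\|^2$.

Choose functions $\chi_1,\chi_2\geq0$ of the distance to $F$ with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_1|^2+|\nabla\chi_2|^2\le25/r^2$, such that $\chi_1$ vanishes beyond distance $2r/3$ and $\chi_2$ vanishes within distance $r/3$. Then
\begin{equation}\label{eq:ims}
\|\nabla(\chi_1f)\|^2+\|\nabla(\chi_2f)\|^2\le\big(\lambda_1+25\ep^2/R^2\big)\|f\|^2 .
\end{equation}
By \eqref{eq:i1} and Cheeger's inequality, $\|\chi_2f\|\le4\ep R\,\|\nabla(\chi_2f)\|$.

Let $\varphi$ be the restriction of $\chi_1f$ to one component $\mathcal K$. Let $\tau\ge0$ be minimal with $|\{\varphi>\tau\}|\le\pi R'^2$. By \eqref{eq:i2}, symmetrization does not increase the energy of $(\varphi-\tau)_+$. So, as in the Faber--Krahn inequality,
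\[
\|(\varphi-\tau)_+\|\le(R'/j_0)\,\|\nabla\varphi\| .
\]
The non-empty superlevel sets of $\min(\varphi,\tau)$ satisfy \eqref{eq:i3}. So Cheeger's inequality gives $\|\min(\varphi,\tau)\|\le\sqrt\ep R\,\|\nabla\varphi\|$. Adding the two bounds, we get $\|\varphi\|\le(R'/j_0+\sqrt\ep R)\|\nabla\varphi\|$.

Sum the squares over all $\mathcal K$ and insert the result in \eqref{eq:ims}. This yields
\[
\lambda_k\ge\lambda_1\ge\big(R'/j_0+\sqrt\ep R\big)^{-2}-25\ep^2/R^2 .
\]
Let $\ep\to0$. Rescaling to unit area multiplies the eigenvalues by $(4+o(1))g$, and $j_0^2/R^2=\pi j_0^2/\log g$.
\end{proof}

\begin{thebibliography}{MRR2}
\bibitem[Agg]{Agg} A. Aggarwal, \emph{Large genus asymptotics for volumes of strata of Abelian differentials}, J. Amer. Math. Soc. 33 (2020).
\bibitem[AM]{AM} N. Anantharaman and L. Monk, \emph{Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps II}, preprint, 2025.
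\bibitem[Boc]{Boc} G. Boccara, \emph{Nombre de repr\'esentations d'une permutation comme produit de deux cycles de longueurs donn\'ees}, Discrete Math. 29 (1980).
\bibitem[Bol]{Bol} B. Bollob\'as, \emph{Random graphs}, 2nd ed., Cambridge University Press, 2001.
\bibitem[BRV]{BRV} L. Bowen, K. Rafi and H. Vallejos, \emph{Benjamini--Schramm limits of high genus translation surfaces}, arXiv:2501.03474.
\bibitem[BS]{BS} A. Broder and E. Shamir, \emph{On the second eigenvalue of random regular graphs}, Proc. 28th FOCS, 1987.
\bibitem[BZ]{BZ} Yu. Burago and V. Zalgaller, \emph{Geometric inequalities}, Springer, 1988.
\bibitem[CMZ]{CMZ} D. Chen, M. M\"oller and D. Zagier, \emph{Quasimodularity and large genus limits of Siegel--Veech constants}, J. Amer. Math. Soc. 31 (2018).
\bibitem[EMZ]{EMZ} A. Eskin, H. Masur and A. Zorich, \emph{Moduli spaces of Abelian differentials: the principal boundary, counting problems, and the Siegel--Veech constants}, Publ. Math. IH\'ES 97 (2003).
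\bibitem[Jan]{Jan} S. Janson, \emph{Random regular graphs: asymptotic distributions and contiguity}, Combin. Probab. Comput. 4 (1995).
\bibitem[Mas]{Mas} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).
\bibitem[MRR1]{MRR1} H. Masur, K. Rafi and A. Randecker, \emph{Expected covering radius of a translation surface}, Int. Math. Res. Not. (2022).
\bibitem[MRR2]{MRR2} H. Masur, K. Rafi and A. Randecker, \emph{Lengths of saddle connections on random translation surfaces of large genus}, arXiv:2412.08727.
\bibitem[Mir]{Mir} M. Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).
\bibitem[RZ]{RZ} K. Rafi and A. Zorich, \emph{Geometry of random flat spheres in the minimal stratum}, arXiv:2612.32701.
\bibitem[Sab1]{Sab1} C. Sabot, \emph{Random walks in random Dirichlet environment are transient in dimension $d\ge3$}, Probab. Theory Related Fields 151 (2011).
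\bibitem[Sab2]{Sab2} C. Sabot, \emph{Random Dirichlet environment viewed from the particle in dimension $d\ge3$}, Ann. Probab. 41 (2013).
\bibitem[Szn]{Szn} A.-S. Sznitman, \emph{Brownian motion, obstacles and random media}, Springer, 1998.
\bibitem[Vee]{Vee} W. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982).
\bibitem[Vor]{Vor} Ya. Vorobets, \emph{Periodic geodesics on generic translation surfaces}, Contemp. Math. 385 (2005).
\bibitem[Wor]{Wor} N. Wormald, \emph{Models of random regular graphs}, Surveys in Combinatorics, Cambridge University Press, 1999.
\end{thebibliography}

\end{document}
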